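\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,hyperref,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}{Example}
\newtheorem*{df}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\haf}{haf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}

\title{Sharp zero-free regions under a spectral condition with applications to algorithms and permanents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

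\begin{abstract}
We prove that the partition function of the Ising model without external field is nonzero whenever its complex symmetric interaction matrix has operator norm less than $1/2$. The constant is best possible. For real matrices this covers the spectral condition $\lambda_{\max}-\lambda_{\min}<1$, under which randomised approximation algorithms are known and beyond which approximation is NP-hard. We obtain a deterministic approximation scheme in this whole range. It runs in quasi-polynomial time in general and in polynomial time on bounded degree graphs. We also show that limiting free energies are analytic there. The same argument applies to spins on spheres, to hafnians and to permanents. In particular, every root of $\per(zI-A)$ has modulus at most $3\|A\|$, and the constant $3$ is optimal.

\medskip
{\footnotesize\noindent Keywords: Ising model, spectral condition, zero-free regions, approximation algorithms, permanents, graph limits.}
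\end{abstract}

\section{Introduction}
Building on work of Barvinok \cite{B16} and of Barvinok and Sober\'on \cite{BS17}, Regts \cite{R18} derived approximation algorithms and limit theorems for edge-coloring models from a single fact: their partition functions have no zeros near the trivial model. His argument has two steps. The first is an induction through partially summed partition functions, which shows simultaneously that they are nonzero and that their logarithmic derivatives are under control. The second is the observation that, in the absence of zeros, a few Taylor coefficients determine the logarithm of the partition function.

The regions found in this way are defined by bounds on the absolute values of the interactions, so they take no account of cancellation between different interactions. For the Ising model, Markov chains are known to mix rapidly under a much weaker assumption, which involves only the extreme eigenvalues of the interaction matrix. This leads to two questions. Does that spectral condition exclude complex zeros? And can the partition function be approximated deterministically under it? To our knowledge both were open for general matrices, even when the spectrum is confined to an arbitrarily short interval of fixed length.

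We answer the first question affirmatively, with the optimal constant, and deduce a deterministic quasi-polynomial time algorithm. We keep both steps of the method, but our induction confines the logarithmic derivatives to a half-plane instead of bounding their size. The following subsections give the background and the precise statements.

\subsection{Partition functions of spin models}
Fix an integer $d\geq1$. Let $\sigma_1,\ldots,\sigma_n$ be independent uniformly random unit vectors in $\R^d$, and let $\sigma\in\R^{dn}$ be their concatenation. For a symmetric matrix $J=J^T\in\C^{dn\times dn}$ the \emph{partition function} is
\begin{equation}\label{eq:Z}
Z(J):=\E\exp\big(\tfrac12\sigma^TJ\sigma\big).
\end{equation}
For $d=1$ the spins are random signs, and this is the Ising model without external field. For $d=2,3$ we get the XY and Heisenberg models, with interactions that need not be isotropic. We write $\|J\|$ for the operator norm of $J$, that is, its largest singular value.

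\begin{ex}\label{ex:intro}
Let $d=1$ and $\beta\in\C$.
\begin{itemize}
\item Let $A$ be the adjacency matrix of a $\Delta$-regular graph whose edges carry signs. Then $Z(\beta A)$ is the partition function of a diluted spin glass. The absolute values in each row of $A$ sum to $\Delta$, while $\|A\|$ can be as small as about $2\sqrt{\Delta-1}$.
\item Let $H$ be a symmetric Hadamard matrix of order $n$ and let $J=\beta H/\sqrt n$. The absolute values in each row sum to $|\beta|\sqrt n$, while $\|J\|=|\beta|$.
\end{itemize}
\end{ex}

The zero-free regions known for arbitrary sign patterns require that $|J_{ij}|=O(1/\Delta)$ on a graph of maximum degree $\Delta$, or that the sums $\sum_j|J_{ij}|$ are bounded; see \cite{BS17,LSS19,BB21,PRS24}. In Example \ref{ex:intro} they give discs in $\beta$ of radius $O(1/\Delta)$ and $O(1/\sqrt n)$. More is known for random instances. Bencs, Huang, Lee, Liu and Regts \cite{BHLLR} treated mean-field spin glasses, and Chen, Wang and Zhang \cite{CWZ26} treated random regular graphs. Our main result holds for every matrix.

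\begin{theorem}\label{thm:main}
Let $J\in\C^{dn\times dn}$ be symmetric with $\|J\|<d/2$. Then $Z(J)\neq0$. For no $d$ can $d/2$ be replaced by a larger constant independent of $n$.
\end{theorem}

Since $\sigma^T\sigma=n$, we have
\begin{equation}\label{eq:shift}
Z(J+cI)=e^{cn/2}Z(J)\qquad(c\in\C).
\end{equation}
If $J$ is real, we can use \eqref{eq:shift} to centre its spectrum at $0$. So under the \emph{spectral condition}
\begin{equation}\label{eq:spectral}
\lambda_{\max}(J)-\lambda_{\min}(J)<d
\end{equation}
we have $Z(\beta J)\neq0$ for all complex $\beta$ with $|\beta|\leq1$. In Example \ref{ex:intro} the two radii become about $1/(4\sqrt{\Delta-1})$ and $1/2$.

\begin{rem}
For particular random models the methods that use the randomness go further. For the Sherrington--Kirkpatrick model, Theorem \ref{thm:main} gives the disc $|\beta|<1/4$, whereas \cite{BHLLR} reaches $|\beta|<1$. Also, Theorem \ref{thm:main} has no analogue with arbitrary external fields; see Example \ref{ex:field}.
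\end{rem}

\subsection{Computing partition functions}
{\bf Randomised computation.} Bauerschmidt and Bodineau \cite{BB19} proved a logarithmic Sobolev inequality under \eqref{eq:spectral} for isotropic interactions. For $d=1$, Eldan, Koehler and Zeitouni \cite{EKZ22} showed that \eqref{eq:spectral} implies rapid mixing of the Glauber dynamics, and Anari, Jain, Koehler, Pham and Vuong \cite{AJKPV} obtained the optimal mixing time. These results allow external fields, and they lead to randomised polynomial time approximation of $Z(J)$; see also \cite{KLR22}.

\medskip\noindent
{\bf Hardness.} Kunisky \cite{K24} gave evidence that for $d=1$ the constant in \eqref{eq:spectral} is a computational threshold. Galanis, Kalavasis and Kandiros \cite{GKK24} confirmed this: for each $\gamma>1$ it is NP-hard to approximate $Z(J)$ for real $J$ with $\lambda_{\max}(J)-\lambda_{\min}(J)<\gamma$.

\medskip\noindent
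{\bf Our contribution.} We reach this threshold without randomness, and we also allow complex interactions, for which there is no Gibbs measure to sample from. Running times count arithmetic operations, and we assume $n\geq2$.

\begin{df}
A \emph{multiplicative $\eps$-approximation} to $a\in\C\setminus\{0\}$ is a number $e^\eta a$ with $\eta\in\C$ and $|\eta|\leq\eps$. The \emph{interaction graph} of $J$ has vertex set $[n]=\{1,\ldots,n\}$, and distinct $i,j$ are adjacent if the $(i,j)$ block of $J$, of size $d\times d$, is nonzero.
\end{df}

\begin{theorem}\label{thm:alg}
Fix $d\geq1$ and $\delta\in(0,1)$. Let $J\in\C^{dn\times dn}$ be symmetric. Suppose that $\|J\|\leq(1-\delta)d/2$, or that $J$ is real and $\lambda_{\max}(J)-\lambda_{\min}(J)\leq(1-\delta)d$. Then for any $\eps\in(0,1)$ a multiplicative $\eps$-approximation to $Z(J)$ can be computed deterministically in time $n^{O(\ln(n/\eps))}$. If the interaction graph has maximum degree at most a fixed $\Delta$, then time $(n/\eps)^{O(1)}$ suffices.
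\end{theorem}

\subsection{Permanents and hafnians}
The \emph{permanental roots} of $A\in\C^{n\times n}$ are the roots of $\per(zI-A)$. Brenner and Brualdi \cite{BB67} bounded them by the spectral radius when $A$ has nonnegative entries. Merris \cite{M75} showed that the real permanental roots of a Hermitian matrix lie between its extreme eigenvalues. For general $A$ they are bounded by $\max_i\sum_j|A_{ij}|$, which leads to Barvinok's algorithm for diagonally dominant matrices \cite{B19}. That bound can be as large as $\sqrt n\,\|A\|$. We know of no earlier bound of the form $C\|A\|$ with an absolute constant $C$.

We find the best such constant. Recall that the \emph{hafnian} of a symmetric $2n\times2n$ matrix $B$ is the sum of $\prod_{\{a,b\}\in M}B_{ab}$ over all perfect matchings $M$ of $[2n]$. Let $\Omega$ be the adjacency matrix of the matching $\{1,2\},\{3,4\},\ldots,\{2n-1,2n\}$.

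\begin{theorem}\label{thm:per}
If $A\in\C^{n\times n}$ and $\|A\|<1/3$, then $\per(I+A)\neq0$. If $A\in\C^{2n\times2n}$ is symmetric and $\|A\|<1/3$, then $\haf(\Omega+A)\neq0$. In both statements the constant $1/3$ is optimal.

For fixed $\delta\in(0,1)$ and $\|A\|\leq(1-\delta)/3$, multiplicative $\eps$-approximations to these numbers can be computed deterministically in time $n^{O(\ln(n/\eps))}$. Time $(n/\eps)^{O(1)}$ suffices if each row and column of $A$ has a bounded number of nonzero entries.
\end{theorem}

So all permanental roots of $A$ lie in the disc $|z|\leq3\|A\|$. After scaling, the algorithm applies to positive definite matrices whose condition number is at most a constant less than $2$. Barvinok \cite{B21} gave a randomised polynomial time algorithm for condition number at most $2$, based on log-concavity.

\subsection{Graph limits}
Here we take $d=1$ and view a symmetric $n\times n$ matrix $J$ as a weighted graph. For a multigraph $H$, possibly with loops, put
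\[
\hom(H,J):=\sum_{\phi:V(H)\to[n]}\ \prod_{uv\in E(H)}J_{\phi(u)\phi(v)}.
\]
Call a sequence of complex symmetric matrices $J_s$ of order $n_s$ \emph{convergent} if $\hom(H,J_s)/n_s$ converges for each connected $H$. For adjacency matrices of bounded degree graphs this is Benjamini--Schramm convergence \cite{L12}, but we impose no degree bound.

Montanari and Ren \cite{MR26} recently proved, under a spectral condition, that the normalised free energy of real Ising models converges along left convergent graph sequences. The absence of zeros gives convergence at complex temperatures as well, and shows that the limit is analytic.

\begin{theorem}\label{thm:limit}
Let $\rho>0$ and let $(J_s)$ be a convergent sequence with $\limsup_s\|J_s\|\leq\rho$. Then $n_s^{-1}\ln Z(\beta J_s)$ converges to a holomorphic function of $\beta$, locally uniformly on the disc $|\beta|<1/(2\rho)$.
\end{theorem}
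Here the branch of the logarithm is the one that vanishes at $\beta=0$.

\subsection{Organisation of the paper}
Section \ref{sec:prel} writes partition functions and hafnians as derivatives of a power of a determinant. Section \ref{sec:absence} proves a nonvanishing theorem for such derivatives, from which the statements about zeros in Theorems \ref{thm:main} and \ref{thm:per} follow. The algorithms are in Section \ref{sec:alg}, and Theorem \ref{thm:limit} is proved in Section \ref{sec:limits}. We end with some questions in Section \ref{sec:remarks}.

\section{Preliminaries}\label{sec:prel}
\subsection{Notation and definitions}
We split the coordinates of $\C^{dn}$ into $n$ consecutive blocks of size $d$. For $y\in\R^{dn}$ we write $y_i\in\R^d$ for its $i$th block and $|y_i|$ for the Euclidean norm of that block. For $S\subseteq[n]$ we write $J_S$ for the principal submatrix of $J$ on the blocks in $S$. For $t\in\C^n$, let $T=T(t)$ be the diagonal matrix that equals $t_i$ on the $i$th block. We write $\partial_i:=\partial/\partial t_i$ and $\N:=\{0,1,2,\ldots\}$.

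Call a function \emph{admissible} if it is a finite or infinite product
\begin{equation}\label{eq:adm}
\Phi(x)=\prod_k(1+c_kx)\qquad\text{with $c_k>0$ and }\sum_kc_k\leq1.
\end{equation}
Such a function is entire, and its Taylor coefficients $\varphi_0=1,\varphi_1,\varphi_2,\ldots$ are nonnegative. Bounding all but finitely many factors by $e^{c_kx}$ shows that
\begin{equation}\label{eq:growth}
\Phi(x)=O(e^{\eta x})\quad\text{as $x\to+\infty$, for every $\eta>0$.}
\end{equation}

\subsection{Gaussian averages}
For a symmetric $X\in\C^{dn\times dn}$ and $t$ near $0$ define
\begin{equation}\label{eq:f}
f_X(t):=\det(I-TX)^{-1/2}=\exp\Big(\sum_{\ell\geq1}\frac{\tr\big((TX)^\ell\big)}{2\ell}\Big).
\end{equation}
For $m\in\N^n$ let $M_m(X):=\partial_1^{m_1}\cdots\partial_n^{m_n}f_X(0)$. By \eqref{eq:f} this is a polynomial in the entries of $X$ with nonnegative coefficients. For admissible $\Phi$ put
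\begin{equation}\label{eq:W}
W_\Phi(X):=\sum_{m\in\N^n}\varphi_{m_1}\cdots\varphi_{m_n}M_m(X).
\end{equation}
If $\Phi$ is a polynomial, then $W_\Phi(X)$ is the value of $\Phi(\partial_1)\cdots\Phi(\partial_n)f_X$ at $t=0$.

\begin{lemma}\label{lem:gauss}
On every bounded set of symmetric matrices, the series \eqref{eq:W} is dominated by a convergent series of constants. In particular $W_\Phi$ is entire. If $X$ is real and positive semidefinite, and $y$ is a centred Gaussian vector with covariance matrix $X$, then
\begin{equation}\label{eq:gauss}
W_\Phi(X)=\E\prod_{i=1}^n\Phi\big(|y_i|^2/2\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $X$ be real and positive semidefinite. For small $t$ we have the Gaussian integral $\E\exp(\sum_it_i|y_i|^2/2)=f_X(t)$. Hence $M_m(X)=\E\prod_i(|y_i|^2/2)^{m_i}$. Now \eqref{eq:gauss} follows by monotone convergence, and both sides are finite by \eqref{eq:growth}.

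Next let $X$ be any symmetric matrix whose entries have modulus at most $r$, and let $Y$ be the matrix with all entries equal to $r$. Then $|M_m(X)|\leq M_m(Y)$. Since $Y$ is positive semidefinite, the series for $W_\Phi(Y)$ converges.
\end{proof}

\subsection{Spin models and hafnians}
The next lemma is the classical Hubbard--Stratonovich transformation, which is also the starting point of \cite{BB19}.

\begin{lemma}\label{lem:spin}
For each $d$ there is an admissible $\Phi_d$ with $\Phi_d'(0)=1$ such that $Z(dX)=W_{\Phi_d}(X)$ for all symmetric $X\in\C^{dn\times dn}$.
\end{lemma}
\begin{proof}
Let $\omega$ be the first coordinate of a uniformly random unit vector in $\R^d$, and let $\nu=d/2-1$. Since $\nu>-1$, the Bessel function of order $\nu$ has only real zeros. If $j_1,j_2,\ldots$ are the positive ones, its product expansion \cite[Chapter XV]{W44} gives
\[
\E e^{u\omega}=\Gamma(\nu+1)(2/u)^\nu I_\nu(u)=\prod_{k\geq1}\big(1+u^2/j_k^2\big).
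\]
For $d=1$ this is the product formula for $\cosh u$. Put $\Phi_d(x):=\E\exp(\sqrt{2dx}\,\omega)$. This is a product as in \eqref{eq:adm} with $c_k=2d/j_k^2$, and $\sum_kc_k=\Phi_d'(0)=d\,\E\omega^2=1$.

Let $X$ be real and positive definite, and let $y$ be as in Lemma \ref{lem:gauss}. Then
\[
Z(dX)=\E_\sigma\E_y\exp\big(\sqrt d\,y^T\sigma\big)=\E_y\prod_{i=1}^n\Phi_d\big(|y_i|^2/2\big)=W_{\Phi_d}(X).
\]
So two entire functions agree on a nonempty open set of real symmetric matrices. They therefore agree on all complex symmetric matrices.
\end{proof}

For hafnians we take $d=2$. Expanding the products in the definition of the hafnian gives, for symmetric $B\in\C^{2n\times2n}$,
\begin{equation}\label{eq:haf}
\haf(\Omega+B)=\sum_{S\subseteq[n]}\haf(B_S),
\end{equation}
where the empty matrix has hafnian $1$. Let $U$ be the block diagonal matrix with $n$ blocks $\frac1{\sqrt2}\left(\begin{smallmatrix}1&\mathrm i\\1&-\mathrm i\end{smallmatrix}\right)$. It is unitary, and $UU^T=\Omega$.

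\begin{lemma}\label{lem:haf}
Let $d=2$ and $\Phi(x)=1+x$. Then $W_\Phi(X)=\haf(\Omega+UXU^T)$ for all symmetric $X\in\C^{2n\times2n}$.
\end{lemma}
\begin{proof}
Both sides are polynomials, so we may assume that $X$ is real and positive definite. Let $y$ be as in Lemma \ref{lem:gauss} and let $w_1,\ldots,w_{2n}$ be the coordinates of $w=Uy$. Then $w_{2i-1}w_{2i}=|y_i|^2/2$ and $\E ww^T=UXU^T=:B$. By Wick's formula, $\E\prod_{i\in S}w_{2i-1}w_{2i}=\haf(B_S)$. Summing over $S$ and using \eqref{eq:gauss} and \eqref{eq:haf} proves the lemma.
\end{proof}

\section{Absence of roots for Gaussian averages}\label{sec:absence}
All our zero-free regions come from the following theorem.

\begin{theorem}\label{thm:absence}
Let $\Phi$ be admissible and let $X\in\C^{dn\times dn}$ be symmetric with $\|X-\frac12I\|<\frac12$. Then $W_\Phi(X)\neq0$.
\end{theorem}
The proof is in Section \ref{sec:proof}. We first derive the consequences and show that they are sharp.

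\begin{cor}\label{cor:spin}
If $J\in\C^{dn\times dn}$ is symmetric and $\|J\|<d/2$, then $Z(J)\neq0$.
\end{cor}
\begin{proof}
Theorem \ref{thm:absence} applies to $X=\frac12I+\frac1dJ$. By Lemma \ref{lem:spin} and \eqref{eq:shift} we have $W_{\Phi_d}(X)=e^{dn/4}Z(J)$.
\end{proof}

\begin{cor}\label{cor:per}
If $A\in\C^{2n\times2n}$ is symmetric and $\|A\|<1/3$, then $\haf(\Omega+A)\neq0$. If $A\in\C^{n\times n}$ and $\|A\|<1/3$, then $\per(I+A)\neq0$.
\end{cor}
\begin{proof}
For the first statement put $X=\frac12I+\frac32U^{-1}A(U^{-1})^T$. Then $\|X-\frac12I\|=\frac32\|A\|<\frac12$ and $\Omega+UXU^T=\frac32(\Omega+A)$. Now apply Lemma \ref{lem:haf} and Theorem \ref{thm:absence}.

For the second statement, define a symmetric $2n\times2n$ matrix $\hat A$ by $\hat A_{2i-1,2j}=\hat A_{2j,2i-1}=A_{ij}$, with all other entries zero. Then
\begin{equation}\label{eq:hat}
\|\hat A\|=\|A\|\qquad\text{and}\qquad\haf(\Omega+\hat A)=\per(I+A),
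\end{equation}
so the first statement applies.
\end{proof}

The constants are optimal because of the phase transition of the mean-field (Curie--Weiss) model.

\begin{prop}\label{prop:sharp}
Let $d\geq1$ and $\eps>0$. For some $n$ there is a symmetric $J\in\C^{dn\times dn}$ with $\|J\|\leq(1+2\eps)d/2$ and $Z(J)=0$. For some $n$ there is an $A\in\C^{n\times n}$ with $\|A\|\leq(1+2\eps)/3$ and $\per(I+A)=0$.
\end{prop}
\begin{proof}
Let $P$ be the $n\times n$ matrix with all entries $1/n$, which is an orthogonal projection. In the first case put $p_n(z):=Z(dz\,P\otimes I_d)$, $\Phi:=\Phi_d$ and $\alpha:=d/2$. In the second case put
\[
p_n(z):=\per(I+zP)=\sum_{k=0}^n\binom nk k!\,(z/n)^k,
\]
and take $\Phi(x):=1+x$ and $\alpha:=1$. Let $\xi$ be a random variable with density $x^{\alpha-1}e^{-x}/\Gamma(\alpha)$ on $(0,\infty)$. In both cases
\begin{equation}\label{eq:pn}
p_n(z)=\E\,\Phi(z\xi/n)^n\qquad(z\geq0).
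\end{equation}
In the first case this follows from Lemma \ref{lem:spin} and \eqref{eq:gauss}, because all blocks $y_i$ are equal to one Gaussian vector with covariance matrix $(z/n)I_d$. In the second case it follows from $\E\xi^k=k!$.

Let $D\subset\C$ be the open $\eps$-neighbourhood of the segment $[0,1]$. Suppose that no $p_n$ has a zero in $D$. As $D$ is convex, $p_n$ has a holomorphic $n$th root $u_n$ on $D$ with $u_n(0)=1$. The $u_n$ are uniformly bounded, since $|p_n(z)|\leq e^{d|z|n/2}$ in the first case and $|p_n(z)|\leq(1+|z|)^n$ in the second. For $x\geq0$ we have $1\leq\Phi(x)\leq e^x$, so \eqref{eq:pn} gives $1\leq p_n(z)\leq(1-z)^{-\alpha}$ for $0\leq z<1$. Hence $u_n\to1$ on $[0,1)$, and by Vitali's theorem $u_n\to1$ on all of $D$.

Now take a real $z\in(1,1+\eps)$. Since $\Phi'(0)=1$, there is an $x>0$ with $\Phi(zx)>e^x$. By \eqref{eq:pn} we have $p_n(z)\geq\Phi(zx)^n\Pr(\xi\geq nx)$. So $\liminf_nu_n(z)\geq\Phi(zx)e^{-x}>1$, a contradiction.

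Thus $p_n(z)=0$ for some $n$ and some $z\in D$, and then $\|2zP-I\|\leq1+2\eps$. In the first case take $J=\frac d2(2zP-I)\otimes I_d$ and use \eqref{eq:shift}. In the second case take $A=\frac13(2zP-I)$, so that $I+A=\frac23(I+zP)$.
\end{proof}

Corollary \ref{cor:spin} and Proposition \ref{prop:sharp} give Theorem \ref{thm:main}. Corollary \ref{cor:per}, Proposition \ref{prop:sharp} and \eqref{eq:hat} give the first part of Theorem \ref{thm:per}. The next example shows what happens when there is an external field.

\begin{ex}\label{ex:field}
Let $d=1$ and $Z(J,h):=\E\exp(\frac12\sigma^TJ\sigma+h^T\sigma)$ for $h\in\C^n$. This equals $Z(J')$ for the matrix $J'=\left(\begin{smallmatrix}J&h\\h^T&0\end{smallmatrix}\right)$. So $Z(J,h)\neq0$ if $\|J\|+\|h\|_2<1/2$.

A bound on the individual entries of $h$ is not enough. Take a star with $m$ leaves. Put the interaction $\mathrm i\theta$ on each edge and a fixed real field $b>0$ on each leaf. Then $Z(J,h)=\re\big(\cosh(b+\mathrm i\theta)^m\big)$, which vanishes when $\tanh b\,\tan\theta=\tan(\pi/(2m))$. For the least positive such $\theta$, the norm $\|J\|=\theta\sqrt m$ tends to $0$ as $m\to\infty$.
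\end{ex}

\subsection{A proof of Theorem \ref{thm:absence}}\label{sec:proof}
We start from $f_X$ and apply the operators $1+c_k\partial_i$ one at a time. As in \cite{R18}, the induction hypothesis concerns both the function and its logarithmic derivatives.

Each operator costs a shift of the domain. This bookkeeping is modelled on the barrier argument of Marcus, Spielman and Srivastava \cite{MSS15} for real stable polynomials. Barvinok \cite{B20} used their work to obtain a zero-free region for mixed discriminants in terms of operator norms. Differential operators with real zeros also appear in the Lee--Yang theorem of Lieb and Sokal \cite{LS81}, and determinants with auxiliary diagonal variables appear in the work of Brydges, Fr\"ohlich and Spencer \cite{BFS82}. Our functions are not polynomials, and in place of real-rootedness we use the following classical inequality.

\begin{lemma}\label{lem:pick}
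Let $r\in\R$ and let $g$ be holomorphic with $\re g\geq0$ on the half-plane $\re w<r$. Then
\[
|g'(w)|\leq\frac{\re g(w)}{r-\re w}.
\]
\end{lemma}
\begin{proof}
If $\re g$ vanishes somewhere, then $g$ is constant by the open mapping theorem. Otherwise $g$ maps one open half-plane into another, and this is the Schwarz--Pick inequality.
\end{proof}

For $r\in\R^n$ let $D_r:=\{t\in\C^n:\re t_i<r_i\text{ for all }i\}$. Let $\F(r)$ be the set of holomorphic functions $f$ on $D_r$ such that
\begin{itemize}
\item[(i)] $f(t)\neq0$ for all $t\in D_r$;
\item[(ii)] $\re\big(\partial_jf(t)/f(t)\big)\geq0$ for all $t\in D_r$ and all $j\in[n]$.
\end{itemize}
We write $\mathbf1$ for the all-ones vector and $e_i$ for the standard basis vectors.

\begin{lemma}\label{lem:base}
If $\|X-\frac12I\|\leq\frac12$, then $f_X$ extends to a function in $\F(\mathbf1)$.
\end{lemma}
\begin{proof}
Let $t\in D_{\mathbf1}$ and $v\in\C^{dn}$. Put $w:=Xv$ and $u:=(I-TX)v=v-Tw$. Expanding the inequality $\|w-\frac12v\|_2^2\leq\frac14\|v\|_2^2$ gives $\re v^*w\geq\|w\|_2^2$. Therefore
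\begin{equation}\label{eq:accretive}
\re u^*w\geq\sum_{a=1}^{dn}(1-\re T_{aa})|w_a|^2\geq0.
\end{equation}
If $u=0$, then \eqref{eq:accretive} forces $w=0$, and so $v=u+Tw=0$. Thus $I-TX$ is invertible for all $t\in D_{\mathbf1}$. Since $D_{\mathbf1}$ is convex, $f_X$ extends to a holomorphic function on it without zeros. This is (i).

Differentiating the determinant gives
\[
\frac{\partial_jf_X}{f_X}=\frac12\sum_{a\text{ in block }j}\big(X(I-TX)^{-1}\big)_{aa}.
\]
For $v=(I-TX)^{-1}e_a$ we have $u=e_a$, and $u^*w$ is the term with index $a$ in this sum. So (ii) follows from \eqref{eq:accretive}.
\end{proof}

\begin{lemma}\label{lem:step}
Let $f\in\F(r)$, let $i\in[n]$ and let $c>0$. Then $(1+c\partial_i)f\in\F(r-ce_i)$.
\end{lemma}
\begin{proof}
Write $g_j:=\partial_jf/f$ and $\tilde f:=(1+c\partial_i)f=f\cdot(1+cg_i)$. By (ii) for $f$ we have
\begin{equation}\label{eq:one}
|1+cg_i|\geq1\quad\text{on }D_r.
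\end{equation}
So $\tilde f$ satisfies (i).

Fix $j\in[n]$, possibly equal to $i$. Locally $g_1,\ldots,g_n$ are the partial derivatives of $\ln f$, so $\partial_jg_i=\partial_ig_j$. Hence
\begin{equation}\label{eq:newg}
\frac{\partial_j\tilde f}{\tilde f}=g_j+\frac{c\,\partial_jg_i}{1+cg_i}=g_j+\frac{c\,\partial_ig_j}{1+cg_i}.
\end{equation}
Let $t\in D_{r-ce_i}$, so that $r_i-\re t_i>c$. As a function of its $i$th variable alone, $g_j$ is holomorphic and has nonnegative real part on the half-plane $\re t_i<r_i$. By Lemma \ref{lem:pick},
\[
c\,|\partial_ig_j(t)|\leq\frac{c}{r_i-\re t_i}\,\re g_j(t)\leq\re g_j(t).
\]
Together with \eqref{eq:one}, this shows that the last term of \eqref{eq:newg} has modulus at most $\re g_j(t)$. So \eqref{eq:newg} has nonnegative real part at $t$, which is (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:absence}]
First suppose that the product \eqref{eq:adm} is finite and that $s:=\sum_kc_k<1$. By Lemma \ref{lem:base} we have $f_X\in\F(\mathbf1)$. Applying Lemma \ref{lem:step} once for each pair $(i,k)$ gives
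\[
\Phi(\partial_1)\cdots\Phi(\partial_n)f_X\in\F\big((1-s)\mathbf1\big).
\]
Since $0\in D_{(1-s)\mathbf1}$, property (i) says that $W_\Phi(X)\neq0$.

Now let $\Phi$ be any admissible function. For $K\geq2$ put $\Psi_K(x):=\prod_{k\leq K}\big(1+(1-1/K)c_kx\big)$. The first case applies to each $\Psi_K$. The Taylor coefficients of $\Psi_K$ increase to those of $\Phi$ as $K\to\infty$. By Lemma \ref{lem:gauss} and dominated convergence, $W_{\Psi_K}\to W_\Phi$ uniformly on bounded sets.

Put $X_z:=\frac12I+z(X-\frac12I)$, and choose $R>1$ with $R\|X-\frac12I\|<\frac12$. None of the functions $z\mapsto W_{\Psi_K}(X_z)$ has a zero in the disc $|z|<R$. Their limit is not identically zero, because $W_\Phi(X_0)\geq1$ by \eqref{eq:gauss}. By Hurwitz's theorem the limit has no zero in this disc. Taking $z=1$ completes the proof.
\end{proof}

\section{Approximation algorithms}\label{sec:alg}
We now apply the Taylor approximation method of Barvinok \cite{B16}, as it is used in \cite{R18}. We treat two functions $q$ of a symmetric matrix $J\in\C^{dn\times dn}$ together, each with its own radius $r_0$:
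\[
q(J)=Z(J),\quad r_0=d/2;\qquad\text{or}\qquad q(J)=\haf(\Omega+J),\quad d=2,\quad r_0=1/3.
\]
In both cases $q(0)=1$, and $q(J)\neq0$ for $\|J\|<r_0$. Also $q$ is multiplicative over direct sums that respect the blocks. For small $z$ write
\[
q(zJ)=\sum_{k\geq0}b_k(J)z^k\qquad\text{and}\qquad\ln q(zJ)=\sum_{k\geq1}L_k(J)z^k.
\]
Both $b_k$ and $L_k$ are homogeneous polynomials of degree $k$ in the entries of $J$. Differentiating in $z$ gives
\begin{equation}\label{eq:newton}
kb_k=\sum_{j=1}^kjL_jb_{k-j}.
\end{equation}
So $L_1,\ldots,L_m$ can be computed from $b_1,\ldots,b_m$ in time $O(m^2)$.

\subsection{Approximating the logarithm}
Since $Z(zJ)$ need not be a polynomial in $z$, we bound the coefficients with Carath\'eodory's inequality rather than by factorising over the roots.

\begin{lemma}\label{lem:coef}
For all symmetric $J$ and all $k\geq1$ we have $|L_k(J)|\leq2dn\,(\|J\|/r_0)^k$. If $\|J\|<r_0$, then $q(J)=\exp\big(\sum_{k\geq1}L_k(J)\big)$.
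\end{lemma}
\begin{proof}
We first show that $|q(J)|\leq e^{dn}$ when $\|J\|<r_0$. For $Z$ this follows from $|\sigma^TJ\sigma|\leq n\|J\|$. For hafnians, note that $\haf B$ is the coefficient of $x_1\cdots x_{2n}$ in $\exp(\frac12x^TBx)$. Cauchy's estimate on the torus $|x_1|=\cdots=|x_{2n}|=1$ gives $|\haf B|\leq e^{n\|B\|}$, and $\|\Omega+J\|\leq4/3$.

Now let $J\neq0$ be any symmetric matrix and put $R:=r_0/\|J\|$. By Corollaries \ref{cor:spin} and \ref{cor:per}, the function $F(z):=\ln q(zJ)$ is holomorphic for $|z|<R$. This gives the second statement. Moreover $F(0)=0$ and $\re F\leq dn$. For $0<r<R$ and $k\geq1$,
\[
L_k(J)r^k=-\frac1\pi\int_0^{2\pi}\big(dn-\re F(re^{\mathrm i\theta})\big)e^{-\mathrm ik\theta}\,\mathrm d\theta.
\]
The expression in parentheses is nonnegative and has mean value $dn$. So $|L_k(J)|r^k\leq2dn$, and we let $r\to R$.
\end{proof}

Suppose that $\|J\|\leq(1-\delta)r_0$. Then $\sum_{k>m}|L_k(J)|\leq2dn\,e^{-\delta m}/\delta$. It follows that
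\begin{equation}\label{eq:m}
\exp\Big(\sum_{k=1}^mL_k(J)\Big),\qquad\text{with }m:=\Big\lceil\frac1\delta\ln\frac{2dn}{\delta\eps}\Big\rceil,
\end{equation}
is a multiplicative $\eps$-approximation to $q(J)$.

\subsection{Computing the coefficients}
\begin{lemma}\label{lem:compute}
For fixed $d$, the numbers $L_1(J),\ldots,L_m(J)$ can be computed in time $n^{O(m)}$, and also in time $2^{O(n+m)}$.
\end{lemma}
\begin{proof}
By \eqref{eq:newton} it suffices to compute $b_1,\ldots,b_m$.

For $Z$ we have $b_k=\E(\sigma^TJ\sigma)^k/(2^kk!)$. We expand the successive powers of $\sigma^TJ\sigma$ as polynomials in $dn$ variables. There are $\binom{dn+2m}{2m}$ monomials of degree at most $2m$, and this number satisfies both bounds. The expectation of a monomial factorises over the blocks. A block contributes $0$ if one of its exponents is odd. If its exponents are $2k_1,\ldots,2k_d$, with sum $2\ell$, it contributes $\prod_a(2k_a-1)!!\big/\prod_{j=0}^{\ell-1}(d+2j)$.

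For hafnians, $b_k=\sum_{|S|=k}\haf(J_S)$ by \eqref{eq:haf}. There are $\binom nk$ terms. Each can be computed in time $2^{O(k)}$, by expanding along a row and storing the hafnians of all principal submatrices.
\end{proof}

For bounded degree we use the idea of Patel and Regts \cite{PR17} that only connected sets contribute to the logarithm. To a monomial of degree $k$ in the entries of $J$ we associate a multigraph with $k$ edges and no isolated vertices: each factor from the $(i,j)$ block gives an edge $ij$, which is a loop if $i=j$.

\begin{lemma}\label{lem:connected}
Every monomial that occurs in the polynomial $L_k$ has a connected multigraph, and hence involves at most $k+1$ vertices.
\end{lemma}
\begin{proof}
Suppose that the vertex set of the multigraph splits into nonempty sets $S$ and $S'$ with no edge between them. Set to zero all entries of $J$ outside $J_S$ and $J_{S'}$. This does not change the coefficient of the monomial. By multiplicativity, $L_k(J)$ becomes $L_k(J_S)+L_k(J_{S'})$, in which the monomial does not occur.
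\end{proof}

\begin{lemma}\label{lem:sparse}
Fix $d$ and $\Delta$. If the interaction graph of $J$ has maximum degree at most $\Delta$, then $L_1(J),\ldots,L_m(J)$ can be computed in time $n^{O(1)}2^{O(m)}$.
\end{lemma}
\begin{proof}
Let $k\leq m$. The terms of $L_k(J)$ whose vertex set is contained in $S$ sum to $L_k(J_S)$. By inclusion--exclusion, those whose vertex set is exactly $S$ sum to
\begin{equation}\label{eq:mobius}
\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}L_k(J_{S'}).
\end{equation}
By Lemma \ref{lem:connected}, this is zero unless $S$ is connected in the interaction graph and $|S|\leq m+1$. Every such $S$ is the vertex set of a walk of length at most $2m$, so all of them can be listed in time $n^{O(1)}2^{O(m)}$. For each one we compute \eqref{eq:mobius} in time $2^{O(m)}$, using the second bound of Lemma \ref{lem:compute}. Adding the results gives $L_k(J)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg} and of the second part of Theorem \ref{thm:per}]
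If $\|J\|\leq(1-\delta)r_0$, we output \eqref{eq:m}. Since $m=O(\ln(n/\eps))$, Lemmas \ref{lem:compute} and \ref{lem:sparse} give the stated running times. Permanents reduce to hafnians by \eqref{eq:hat}.

It remains to treat real $J$ with $\lambda_{\max}-\lambda_{\min}\leq(1-\delta)d$. All eigenvalues lie within distance $d$ of $J_{11}$. By bisection, with a bounded number of tests for positive definiteness, we find a real number $c$ within $\delta d/4$ of $(\lambda_{\max}+\lambda_{\min})/2$. Then $\|J-cI\|\leq(1-\delta/2)d/2$, and $J-cI$ has the same interaction graph as $J$. We apply the first case to $J-cI$ and use \eqref{eq:shift}.
\end{proof}

\section{Graph limits and the Ising model}\label{sec:limits}
In this section $d=1$ and $q=Z$. As in \cite{R18}, the point is that each Taylor coefficient is a linear combination of subgraph counts.

\begin{proof}[Proof of Theorem \ref{thm:limit}]
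Fix $k$. The polynomial $L_k$ is invariant under relabelling the vertices, and setting the entries outside $J_S$ to zero turns it into $L_k(J_S)$. So the coefficient of a monomial depends only on the isomorphism type of its multigraph, and not on $n$. By Lemma \ref{lem:connected} there are constants $a_H$ such that
\[
L_k(J)=\sum_Ha_H\inj(H,J).
\]
Here $H$ runs over the connected multigraphs with $k$ edges, and $\inj(H,J)$ is the part of the sum $\hom(H,J)$ that comes from injective maps. By M\"obius inversion over the partitions of $V(H)$, the number $\inj(H,J)$ is a fixed linear combination of numbers $\hom(H',J)$. Each $H'$ arises from $H$ by identifying vertices and keeping all edges, so it is connected. Hence $L_k(J_s)/n_s$ converges to a limit $\ell_k$.

Let $\rho'>\rho$. For all large $s$ we have $\|J_s\|\leq\rho'$, and then Lemma \ref{lem:coef} gives $|L_k(J_s)|/n_s\leq2(2\rho')^k$ for every $k$. By dominated convergence,
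\[
\frac{\ln Z(\beta J_s)}{n_s}=\sum_{k\geq1}\frac{L_k(J_s)}{n_s}\beta^k\longrightarrow\sum_{k\geq1}\ell_k\beta^k
\]
uniformly on compact subsets of the disc $|\beta|<1/(2\rho')$. Letting $\rho'$ decrease to $\rho$ finishes the proof.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}
We have found the largest ball around $0$, in operator norm, on which the Ising partition function has no zeros for any $n$. On real matrices its radius agrees with the threshold for NP-hardness in \cite{GKK24}. The following questions are not settled here.
\begin{itemize}
\item For dense matrices our algorithms take quasi-polynomial time. Is there a deterministic polynomial time algorithm under \eqref{eq:spectral}?
\item The randomised algorithms allow arbitrary real external fields, and ours do not. Example \ref{ex:field} shows that one cannot simply scale $J$ while keeping the field fixed. Is there a zero-free path along which the field varies as well?
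\item Our proof needs the Laplace transform of a spin to be a function of $|y_i|^2$. This fails for the Potts model with three or more colors. Does a spectral condition exclude zeros for that model?
\end{itemize}

\end{document}
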